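# Cubic threefolds in characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Cassels–Swinnerton-Dyer conjecture for cubic threefolds over an arbitrary field of characteristic two: a cubic form in five variables that has a zero over an extension of degree prime to three has a zero over the ground field. The degree of the point is lowered by a descent among semistable objects of the Kuznetsov component of a lift, which ends with a Pfaffian quadric section. The remaining degrees are treated by taking residual intersections with rational and elliptic curves.

## 1. Introduction

Consider a cubic hypersurface $X\subset\mathbb P^n$ over a field $k$. Call a closed point of $X$ *coprime* if its degree is prime to three. Cassels and Swinnerton-Dyer conjectured that $X$ has a rational point as soon as it has a coprime point. This is the cubic analogue of Springer's theorem on quadrics, and it was formulated in every dimension by Coray [Co]. For surfaces it was recently proved by Alexeev and Schreieder [AS, Theorem 1.2].

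**Theorem 1.** *Over any field, a cubic form in four variables that has a non-trivial zero over an extension of degree prime to three has a non-trivial zero over the ground field.*

The earlier results include the following.

- The conjecture is classical for plane cubics and for points of degree two. Coray proved it in all dimensions over $p$-adic fields [Co].
- Coray reduced the case of smooth surfaces to points of degree $4$ and $10$. His method was developed by Colliot-Thélène [CT], and Voisin eliminated degree $10$ by means of rank two bundles [V1].
- Voisin showed that bounds of Coray's type fail for quartic threefolds. Her boundedness question for cubic threefolds is left open in [V2].

In this paper we settle the conjecture in five variables in characteristic two. Neither smoothness of $X$ nor perfectness of $k$ is required.

**Theorem 2** (Section 4.4). *Let $k$ be a field of characteristic two. A cubic hypersurface $X\subset\mathbb P^4_k$ with a coprime point has a rational point.*

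The proof has two parts. The first takes place on a lift to characteristic zero.

**Theorem 3** (Sections 3 and 4). *Let $X$ be a smooth cubic threefold with a coprime point, over a field of characteristic zero. After a finite tower of quadratic extensions, $X$ has a coprime point of degree at most $11$.*

**Theorem 4** (Section 2.3). *Over a perfect field of characteristic two, a cubic threefold with a coprime point of degree at most $11$ has a rational point.*

The characteristic is needed only for points of degree $10$ and $11$. We are unable to treat these in other characteristics, where the conjecture for threefolds remains open.

The methods combine classical residuation with stability conditions. Section 2 contains the proof of Theorem 4. In Section 3, a coprime point is viewed as a semistable object of the Kuznetsov component, and successive extensions bring its class down to that of a rank nine bundle. Such extensions were used over $\mathbb C$ by Li, Lin, Pertusi and Zhao [LLPZ] to compare moduli spaces. Here only classes defined over $k$ are available, and the last two steps require skew-symmetric forms. In Section 4, the Pfaffian of one more skew-symmetric form produces a point of small degree.

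## 2. Some residual intersections

Throughout, $X=\{F=0\}\subset\mathbb P^4_k$.

### 2.1. Preliminaries

By Theorem 1, a coprime point contained in a $k$-hyperplane yields a rational point. This applies to points of degree $2$ or $4$. In particular, a tower of quadratic extensions, separable or not, has no effect on the existence of a rational point.

If a cubic is defined over a discrete valuation ring, an effective zero-cycle on the generic fibre specializes, by flat closure, to an effective zero-cycle of the same degree. Following Ma and [AS], we combine this with lifting.

**Lemma 5.** *Let $k$ be perfect of positive characteristic. Suppose that $X(k)=\emptyset$, and that $X(L)\ne\emptyset$ for a finite extension $L$. Then $X$ has a lift over the Witt ring $W(k)$ with smooth generic fibre and with a $W(L)$-point.*

*Proof.* By Chevalley's theorem $k$ is infinite. The triple points of $X_{\bar k}$ form a Galois-stable linear space, so there are none.

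If the given $L$-point is a double point, write $F=x_0q+g$ over $L$, where $q\neq0$ and $g$ do not involve $x_0$. For $q(y)\ne0$, the point $(-g(y)/q(y),y)$ is smooth. So $X$ always has a smooth $L$-point, and Hensel's lemma applies to any lift of $F$ with smooth generic fibre. ∎

The next lemma is Springer's argument, with a condition that lowers the degree of the interpolating curve.

**Lemma 6.** *Let $L=k(t)$ be separable of degree $n$ prime to three, and let $z\in L^5$ be a non-trivial zero of $F$. Suppose that $\operatorname{Tr}_{L/k}(t^jz)=0$ for $0\le j\le m$. Then $X$ has a rational point, or a coprime point of degree at most $2n-3m-6$.*

*Proof.* Let $p$ be the minimal polynomial of $t$. Write $z=\gamma(t)/p'(t)$, with $\gamma\in k[T]^5$ of degree $e<n$. By Euler's formula, $\operatorname{Tr}(t^{n-1-e}z)$ is the leading coefficient of $\gamma$. Hence $e\le n-m-2$.

Divide $\gamma$ by the greatest common divisor of its coordinates, and still denote its degree by $e$. If $X(k)=\emptyset$, the polynomial $F(\gamma)$ has degree exactly $3e$. It is divisible by $p$, and the quotient has degree $3e-n$. Reducing $\gamma$ modulo an irreducible factor of this quotient of degree prime to three gives the required point. ∎

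### 2.2. Five points

We adapt the choice of tangent vectors made in [AS, Section 4] for four points on a surface.

**Proposition 7.** *Over a perfect field, a cubic threefold with a closed point $P$ of degree five has a rational point.*

*Proof.* By Lemma 5 and specialization we may assume that $k$ has characteristic zero. We may also assume that $P$ spans $\mathbb P^4$, so that over $\bar k$ it consists of the coordinate points $e_i$.

The linear relations among the first order jets of quadrics at $P$ form a $k$-vector space $\mathsf A$. A functional $Q\mapsto\sum_i\partial_{v_i}Q(e_i)$ vanishes on all quadrics exactly when the matrix $v=(v_{ij})$ is alternating. So $\dim\mathsf A=10$. When all the rows $v_i$ are non-zero, they define a scheme $P_v$ of length ten supported on $P$.

We claim that a general $P_v$ is the divisor $2P$ on a unique elliptic normal quintic $\Gamma$ with $2P\sim2H$. Such curves through $P$ depend on nine parameters. Five come from a five-pointed curve of genus one with a non-trivial two-torsion class $H-P$, and four from the diagonal torus.

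On such a curve $2P$ is cut out by a quadric $Q_0$. By Riemann–Roch it imposes nine conditions on quadrics, as does each of its subschemes of length nine. So $2P=P_v$ for a unique $[v]\in\mathbb P(\mathsf A)$.

The ideal of $P_v$ is $(I_\Gamma,Q_0)$. Its linear syzygies do not involve $Q_0$, since $I_\Gamma$ is prime, and they involve all five Pfaffian quadrics of $\Gamma$. Therefore $P_v$ determines $\Gamma$. The map $\Gamma\mapsto[v]\in\mathbb P^9$ is injective, hence dominant, which proves the claim.

Let $a_{ij}$ be the coefficient of $x_i^2x_j$ in $F$. The inclusion $P_v\subset X$ amounts to the five equations $\sum_ja_{ij}v_{ij}=0$. They have a non-zero solution in $\mathsf A$, all of whose rows are non-zero by Galois conjugation. Over the set of matrices with non-zero rows, the cubics containing $P_v$ form a vector bundle. Deforming $(F,v)$ over $k[[u]]$ and specializing back, we may thus suppose that $v$ is general.

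By uniqueness, $\Gamma$ is then defined over the ground field. Either $\Gamma\subset X$, or $X\cdot\Gamma=2P+P'$ with $P'\sim H$. In both cases $X$ contains a hyperplane section of $\Gamma$. This has degree five, and Theorem 1 applies. ∎

### 2.3. Up to eleven points

*Proof of Theorem 4.* We argue by induction on the degree $n$, for all perfect fields of characteristic two at once. The cases $n\le5$ have been treated. Let $L$ be the residue field and $z\in L^5$ the point. By induction we may assume that $L/k$ has no proper intermediate field. The space
$$V'=\{c\in L:\ \operatorname{Tr}(cz)=0\},$$
which defines the Gale transform of the point, has dimension at least $n-5$.

Suppose $n=7$ or $8$, and choose independent $a,b\in V'$. Lemma 6 applies to $az$ and $t=b/a$, with $m=1$. It gives a coprime point of degree at most $2n-9<n$.

Suppose $n=10$ or $11$. Squaring is a semilinear bijection of $L$, so $\{a:a^2\in V'\}$ is a $k$-subspace of the same dimension as $V'$. Choose a five-dimensional subspace $A$ of it. The five bilinear forms $\operatorname{Tr}(abz_i)$ are alternating on $A$, so their common isotropic planes form a linear section of $G(2,A)$.

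This Grassmannian has dimension six and degree five. By specialization from a general linear section of codimension six, our section supports an effective zero-cycle of degree five. Hence there is an isotropic plane $\langle a,b\rangle$ over an extension $k'$ of degree $1$, $2$, $4$ or $5$. It suffices to prove that $X(k')\neq\emptyset$.

If $L\otimes k'$ is not a field, or has a proper intermediate field, this follows by induction. Otherwise $t=b/a$ generates it, and
$$\operatorname{Tr}(a^2z)=\operatorname{Tr}(abz)=\operatorname{Tr}(b^2z)=0.$$
Lemma 6 applies to $a^2z$ with $m=2$, and gives a coprime point of degree at most $2n-12<n$. ∎

## 3. The Kuznetsov component

Until Section 4.4, $k$ is a subfield of $\mathbb C$ and $X$ is smooth. We shall contradict the following assumption.

*Hypothesis* (H). $X$ has no coprime point of degree at most $11$.

Lengths are dimensions over $k$. Under (H), a finite sheaf of length at most $12$ has length divisible by three. By Theorem 1 no hyperplane section has a coprime point, so every curve on $X$ has degree divisible by three.

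### 3.1. An invariant modulo three

For $G\in D^b(X)$, let $r$ be its rank, and write $c_1=cH$ and $d=c_2\cdot H$. Then $3\mid d$. Riemann–Roch on a hyperplane section gives
$$h(G):=\chi(G)-\chi(G(-1))=r+\tfrac32c(c+1)-d .$$

*Definition.* Let $\epsilon(G)=\chi(G)-r-c\in\mathbb Z/3$, and let $\mathbb DG=R\mathcal Hom(G,\mathcal O(-1))$.

The invariant $\epsilon$ is additive and vanishes on $\mathcal O$. Since $h\equiv r \pmod 3$ and $\chi(\mathbb DG)=-\chi(G(-1))$, we have
$$\epsilon(G(1))=\epsilon(G),\qquad \epsilon(\mathbb DG)=-\epsilon(G).$$

**Lemma 8.** *Let $Y$ be a finite union of hyperplane sections, curves and points, with no coprime point. Then $\epsilon$ vanishes on sheaves supported on $Y$.*

*Proof.* By dévissage it is enough to consider $\mathcal O_D$, with $D\subset Y$ integral. Points and hyperplane sections are clear. For a curve with normalization $\tilde D$, both $\chi(\mathcal O_{\tilde D})-\chi(\mathcal O_D)$ and $2\chi(\mathcal O_{\tilde D})$ are degrees of zero-cycles on $D$. ∎

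**Lemma 9.** *An integral curve $D\subset X$ has no coprime point if $\deg D\le6$, or if $\deg D=9$ and $h^1(\mathcal O_D)\le11$.*

*Proof.* In the first case $h^1(\mathcal O_D)\le\binom52=10$. Put $m=10$ in the first case and $m=11$ in the second.

If $y\in D$ is coprime, then $\gcd(\deg y,\deg D)$ divides $m$. Twisting $\mathcal O_D$ and taking successive kernels of surjections onto $k(y)$, we obtain a torsion-free sheaf of rank one on $D$ with Euler characteristic $\chi(\mathcal O_D)+m>0$. The cokernel of a non-zero section has length $m$, against (H). ∎

### 3.2. Stability

The Kuznetsov component $\mathrm{Ku}$ consists of the objects $G$ with $H^*(G)=H^*(G(-1))=0$. Over $\mathbb C$ it contains the sheaves
$$\mathcal I_\ell,\qquad \mathcal K_\ell=\ker(\mathcal O^3\to \mathcal I_\ell(1)),\qquad \mathcal K_x=\ker(\mathcal O^4\to\mathcal I_x(1)),$$
where $\ell$ is a line and $x$ a point of $X$. The classes of $\mathcal I_\ell$ and $\mathcal K_\ell$ form a basis of its numerical Grothendieck group. Put
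$$Z(G)=c+\frac r2-\frac{ir}{2\sqrt3},\qquad \zeta=e^{i\pi/3}.$$
The Euler form is $\chi(A,B)=2\sqrt3\operatorname{Im}\big(\zeta^{-1}\overline{Z(A)}Z(B)\big)$. We measure phases in degrees, and use the following known results.

1. There is a stability condition $\sigma$ with central charge $Z$. The Serre functor $\mathsf S$ preserves semistability and raises phases by $300^\circ$ [BMMS, BLMS, PY]. So a non-zero morphism between semistable objects raises the phase by an amount between $0^\circ$ and $300^\circ$.
2. The sheaves $\mathcal K_\ell$, $\mathcal K_x$, $\mathcal I_\ell$ are stable, of phases $-90^\circ$, $-60^\circ$, $-30^\circ$ [PY, B+]. For $m\geq2$ there is a slope-stable and $\sigma$-stable bundle $U_m$ of class $m[\mathcal I_\ell]$ and phase $-30^\circ$, such that $U_m(1)$ is Ulrich [LMS, FP].
3. Serre-invariant stability conditions are unique up to $\widetilde{GL}{}_2^+(\mathbb R)$ [FP, Theorem 1.1]. Since $\mathbb D\mathcal K_\ell\simeq\mathcal K_\ell$, the functor $\mathbb D$ therefore preserves semistability and changes a phase $\phi$ into $-180^\circ-\phi$.
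4. The Harder–Narasimhan factors $G_i$ of $G$ satisfy $\sum\operatorname{ext}^1(G_i,G_i)\le \operatorname{ext}^1(G,G)$ [FP, Proposition 3.4].
5. Moduli spaces of stable objects of primitive class are smooth and irreducible [LLPZ, Theorem 1.4].

The construction of $\sigma$ by tilting works over $k$, and semistability and Harder–Narasimhan filtrations commute with field extensions [BLMNPS, Section 14]. Below, "factor" means Harder–Narasimhan factor.

The next lemma is a variant of the extension arguments of [LLPZ, Section 2].

**Lemma 10.** *Let $A,B$ be semistable, with $0^\circ<\phi(B)-\phi(A)<180^\circ$, and let $A\to C\to B$ be a non-split extension. The central charges of the factors of $C$ lie in the parallelogram spanned by $Z(A)$ and $Z(B)$, and differ from $Z(A)$ and $Z(B)$. If $\phi(B)-\phi(A)<120^\circ$, such an extension exists.*

*Proof.* The factors have phases between $\phi(A)$ and $\phi(B)$. So their charges are non-negative combinations of $Z(A)$ and $Z(B)$, with sum $Z(A)+Z(B)$.

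Suppose that $C$ has a factor $B'$ of phase $\phi(B)$. The kernel of $B'\to B$ is a subobject of $A$ of phase $\phi(B)$, hence zero. If some factor has charge $Z(A)$ or $Z(B)$, there is such a $B'$ with $Z(B')=Z(B)$, and it splits the extension.

Finally, for a difference of phases less than $120^\circ$ we have $\chi(B,A)<0$. By (1), the only odd degree that can contribute is one. ∎

An object of $\mathrm{Ku}$ defined over $k$ has $h=0$, hence $3\mid r$, hence $Z\in\mathbb Z[\zeta]$. We write $(a,b)$ for $(a+ib\sqrt3)/2$, where $a\equiv b \pmod 2$.

*Definition.* Let $\Sigma\subset\mathbb Z[\zeta]$ be the set of central charges of non-zero semistable objects defined over $k$.

**Lemma 11.** *The set $\Sigma$ is stable under conjugation and under multiplication by $\zeta$. It contains $i\sqrt3$, and the degree of every closed point of $X$. In particular it contains $3$.*

*Proof.* The symmetries come from (1) and (3). For a closed point $W$ of degree $n$, the push-forward $\mathcal K_W$ of $\mathcal K_x$ from the residue field is semistable, of charge $n\zeta^{-1}$. By (H), any $k$-line cuts out a point of degree three.

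By Bott's formula, the bundle $G=\Omega^2_{\mathbb P^4}(2)|_X$ lies in $\mathrm{Ku}$. Its charge is $-i\sqrt3$. The sequence
$$0\to G\to\mathcal O^{10}\to\mathcal O(1)^5\to\mathcal O(2)\to0$$
gives $\operatorname{Ext}^1(G,G)=H^3(G(-2))$, which has dimension ten. A semistable object has $\operatorname{ext}^1\geq1+3|Z|^2$. By (4), either $G$ is semistable or one of its factors has $|Z|=1$. In the latter case, Lemma 10 applied to the basis $1,\zeta$ shows that $1+\zeta\in\Sigma$. ∎

### 3.3. The descent

We use the hexagonal norm
$$s(Z)=\max_j\,2\operatorname{Re}(\zeta^jZ),\qquad s(a,b)=\max\Big(|a|,\frac{|a|+3|b|}2\Big).$$
Call $(a,b)$ *coprime* if $3\nmid a$, or equivalently if $3\nmid s(a,b)$. An object with coprime charge has a factor with coprime charge.

**Proposition 12.** *Suppose that $k$ is quadratically closed and that $X$ has a coprime point. Then $(5,-3)\in\Sigma$.*

*Proof.* Let $s_0$ be the least norm of a coprime element of $\Sigma$. We first show that $s_0\le7$. Assume that $s_0\geq8$.

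*Step 1. Every lattice point $(s_0,b)$ with $3|b|<s_0$ belongs to $\Sigma$.*

By symmetry one of them, say $Z$, does. Let $Z'=Z\pm i\sqrt3$ be a neighbouring one. Since $|\arg Z|<30^\circ$, Lemma 10 applies to $Z$ and $\pm i\sqrt3$. As $s(i\sqrt3)=3$, the only points of the parallelogram of norm at least $s_0$ lie on the segment $[Z,Z']$. So a coprime factor of the extension has charge $Z'$.

*Step 2. The case $s_0\geq11$.*

Take $Z=(s_0,1)$ if $s_0$ is odd. If $s_0$ is even, then $s_0\geq14$, and we take $Z=(s_0,2)$. Lemma 10 applies to $Z$ and $3\zeta^2=(-3,3)$. Both $3\zeta^2$ and $Z+3\zeta^2$ have norm less than $s_0$. So does every point of the parallelogram other than $Z$, a contradiction.

*Step 3. The case $s_0=2m$, with $m=4$ or $5$.*

By Step 1 there is a semistable $E$ of phase $-60^\circ$ and charge $m\zeta^{-1}$, that is, with $r=3m$ and $c=-m$. For any $G\in\mathrm{Ku}$, Riemann–Roch gives
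$$\chi\big((\wedge^2G)(1)\big)=\tfrac12(c+r)(3c+r+3).\tag{i}$$
For $E$ this equals $3m$. By (1), the group $H^j(E\otimes E(1))=\operatorname{Ext}^j(\mathbb DE,E)$ vanishes unless $j=0,1$. So there is a non-zero skew-symmetric map $\xi:\mathbb DE\to E$.

Its cone $N$ is a non-split extension of $\mathbb DE[1]$ by $E$. The three non-zero vertices $m\zeta^{-1},m,m\zeta$ of the parallelogram are the midpoints of distinct sides of the hexagon $s=2m$. All its other points therefore have smaller norm. By Lemma 10 and minimality, $N$ is semistable of phase $0^\circ$.

For $G\in\mathrm{Ku}$ and a geometric point $x$, Serre duality on $X$ and the definition of $\mathcal K_x$ give
$$\operatorname{Hom}(G,\mathcal O_x[j])=\operatorname{Hom}(\mathcal K_x,G[1-j])^\vee.\tag{ii}$$
For $G=E$ and $j\neq0$ this vanishes, unless $j=1$ and $\mathcal K_x$ is one of the finitely many stable constituents of $E$. So $E$ is a vector bundle outside a finite set. There, $\operatorname{Hom}(N,\mathcal O_x)\ne0$ wherever $\xi$ is singular, and this non-vanishing is a closed condition on $X$.

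If $m=5$ the rank is odd, and $\xi$ is singular everywhere. If $m=4$, it is singular where its Pfaffian, a section of $\mathcal O(2)$, vanishes. Since $k$ is quadratically closed, every quadric in $\mathbb P^4$ contains a $k$-line. In both cases we obtain a point $W$ of degree three with $\operatorname{Hom}(N,\mathcal O_W)\neq0$.

By (ii), $\operatorname{Ext}^1(N,A)\ne0$ for $A=\mathsf S\mathcal K_W[-2]$. This object is semistable, of phase $-120^\circ$ and charge $(-3,-3)$. Now $s(-3,-3)=6$ and $s(2m-3,-3)=m+3$ are both less than $2m$. Lemma 10 contradicts minimality.

*Step 4. The case $s_0\in\{2,4,5,7\}$.*

The elements of norm seven form a single orbit under the symmetries of Lemma 11. This orbit contains $(7,1)$ and $(5,\pm3)$, so the case $s_0=7$ is done. In the other cases we apply Lemma 10.

- If $s_0=5$, use $(5,1)$ and $(0,2)$. Apart from its vertices, the parallelogram contains the lattice points $(1,1),(2,2),(3,1),(4,2)$. An unstable extension would have a factor of charge $(1,1)$ or $(2,2)$, against minimality. So $(5,3)\in\Sigma$.
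- If $s_0=4$, use $(4,0)$ and $(3,1)$. An unstable extension would have a factor of charge $(2,0)$. So $(7,1)\in\Sigma$.
- If $s_0=2$, use the basis $(2,0),(3,1)$, and then the basis $(2,0),(5,1)$. Again $(7,1)\in\Sigma$. ∎

### 3.4. A bundle of rank nine

The charge $(5,-3)$ means that $r=9$ and $c=-2$. For such a sheaf, slope-stability is the following condition.

(S) *Every non-zero subsheaf has $c\le-1$, and every subsheaf of rank at least five has $c\le-2$.*

**Proposition 13.** *Suppose that $(5,-3)\in\Sigma$. Over $k((u))$ there is a vector bundle $E\in\mathrm{Ku}$, with $r=9$ and $c=-2$, such that:*

- *$E$ is $\sigma$-stable of phase between $-60^\circ$ and $-30^\circ$, and satisfies* (S);
- *$E(1)$ and $E^\vee$ have no higher cohomology, $h^0(E(1))=21$ and $h^0(E^\vee)=6$;*
- *there is a surjection $\pi:E\to\mathcal O$ for which $H^0(E(1))\to H^0(\mathcal O(1))$ has rank at least four.*

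*Proof.* The class $2[\mathcal K_\ell]+5[\mathcal I_\ell]$ is primitive. By (5), its moduli stack is smooth and geometrically irreducible, and by assumption it has a $k$-point. So every non-empty open substack has a $k((u))$-point. The conditions are open, and it suffices to find one example over $\mathbb C$.

Take skew lines $\ell,\ell'$, and successive non-split extensions
$$\mathcal K_\ell\to E_4\to U_2,\qquad \mathcal K_{\ell'}\to E_5\to U_3,\qquad E_4\to E\to E_5 .$$
If $E_4$ or $E_5$ were $\sigma$-unstable, its first factor would have class a multiple of $[\mathcal I_\ell]$. As in Lemma 10, this factor would embed into the stable object $U_m$ and split the extension. So $E_4$ and $E_5$ are $\sigma$-stable. Their classes form a basis, so $E$ exists and is $\sigma$-stable.

Likewise, a saturated non-zero subsheaf of $E_4$ or $E_5$ with $c\geq0$ would map isomorphically onto $U_m$. A saturated subsheaf of $E$ of rank at least five with $c=-1$ would then map isomorphically onto $E_5$. This proves (S).

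The bundle $E$ degenerates to $E_0=\mathcal K_\ell\oplus\mathcal K_{\ell'}\oplus U_2\oplus U_3$. The statements on cohomology hold for $E_0$, by the Ulrich property and the sequence
$$0\to\mathcal O(-1)\to\mathcal O^3\to\mathcal K_\ell^\vee\simeq\mathcal K_\ell(1)\to\mathcal O_\ell(-1)\to0.$$
A projection $\mathcal K_\ell\subset\mathcal O^3\to\mathcal O$ sends $H^0(\mathcal K_\ell(1))$ onto the equations of a plane through $\ell$. General planes through $\ell$ and $\ell'$ meet in a single point, which is not on $X$. This provides $\pi$ for $E_0$. Since there is no higher cohomology, these properties pass to $E$. ∎

## 4. The Pfaffian

We show that (H) is incompatible with the existence, over the ground field, of a bundle $E$ as in Proposition 13. We write $G^*=G^\vee(-1)$.

### 4.1. A skew-symmetric form

Let $\mathcal N=\ker\pi$. It has $r=8$, $c=-2$ and $\epsilon\ne0$. The bundle $\mathcal N(-1)$ is acyclic, and the only cohomology of $\mathcal N$ is $H^1(\mathcal N)=k$. Moreover $h^0(\mathcal N(1))\le17$.

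As in Step 3, formula (i) and the phase of $E$ give $h^0((\wedge^2E)(1))\geq21$. The sequence
$$0\to(\wedge^2\mathcal N)(1)\to(\wedge^2E)(1)\to\mathcal N(1)\to0$$
therefore yields a non-zero skew-symmetric map $\xi:\mathcal N^*\to\mathcal N$. Its Pfaffian is a section of $\mathcal O(2)$. We prove that it can be neither non-zero nor zero.

### 4.2. The quadric section

**Proposition 14.** *The Pfaffian of $\xi$ is zero.*

*Proof.* Otherwise it defines a surface $S$ with trivial dualizing sheaf. The cokernel $\mathcal V$ of $\xi$ has $\epsilon(\mathcal V)=2\epsilon(\mathcal N)\neq0$. By Lemma 8, $S$ is not supported on hyperplane sections, so it is integral.

The sheaf $\mathcal V$ is torsion-free of rank two on $S$. The Pfaffian adjugate of $\xi$ gives a perfect alternating pairing $\mathcal V\otimes\mathcal V\to\mathcal O_S(1)$. The resolution of $\mathcal V$ shows that $\mathcal V$ and $\mathcal V(-1)$ have cohomology only in degree one, of dimension one. It also gives $h^0(\mathcal V(1))\le17-5=12$.

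Choose a four-dimensional space $U$ of linear forms annihilating $H^1(\mathcal V(-1))$. Its base point is rational, so it is not on $X$. Hence
$$M=\ker(U\otimes\mathcal O_S\to\mathcal O_S(1))$$
is a bundle of rank three. The generator of $H^1(\mathcal V(-1))$ comes from a non-zero map $\varphi:M\to\mathcal V$.

*First case: $\varphi$ has rank two.* Pulling back the pairing gives a non-zero section $\theta$ of $(\wedge^2M^\vee)(1)=M(2)$. Where $\theta$ does not vanish, the complex
$$0\to\mathcal O_S(-2)\xrightarrow{\theta}M\to\mathcal V\to0$$
is exact. The components of $\theta$ are four quadrics satisfying a linear syzygy, so two of them, $Q_1$ and $Q_2$, are independent on $S$. By Lemma 8, the scheme $Y=S\cap\{Q_1=Q_2=0\}$ has a coprime point $y$.

Let $D\subset Y$ be an integral curve. It is a proper subscheme of the complete intersection $C=S\cap\{Q_1=0\}$, of degree twelve, so $\deg D\le9$. We have $\omega_C=\mathcal O_C(2)$ and $h^0(\omega_C)=13$. The sections of $\omega_D\subset\omega_C$ vanish on the support of $\mathcal I_{D/C}$, which is a curve, so $h^1(\mathcal O_D)\le10$. By Lemma 9, $D$ has no coprime point. Thus all the coprime points of $Y$ are isolated.

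The intersection number $S\cdot Q_1\cdot Q_2=24$ is a sum of non-negative contributions of the connected components of $Y$ [F, Section 12.2]. Each is the degree of a zero-cycle on that component, and an isolated point contributes a positive multiple of its degree. Since $\deg y\geq13$, the contribution of $y$ is $\deg y$. The remainder is at most $11$ and prime to three. So another isolated point is coprime of degree at most $11$, against (H).

*Second case: $\varphi$ has rank one.* Let $\mathcal L$ be the saturation of its image. Since $M(1)$ is globally generated, $\mathcal L(1)$ has a non-zero section. Pairing with it gives
$$0\to\mathcal L\to\mathcal V\to\mathcal I_Y(2)\to0$$
for some $Y\subset S$, ideals being taken in $\mathcal O_S$. Let $D$ be the purely one-dimensional part of $Y$, and let $\lambda$ be the length of $\mathcal I_D/\mathcal I_Y$. By self-duality $\mathcal L(1)=\mathcal I_D^\vee$, whence
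$$0\to\mathcal O_S\to\mathcal L(1)\to\omega_D\to0.$$
The curve $D$ is not empty, because $\operatorname{Hom}(M,\mathcal O_S(-1))=0$. From the cohomology of $\mathcal V$ we get $h^1(\mathcal O_D)\le11$, $h^1(\mathcal O_D(1))=0$, and
$$3\deg D=20-2\chi(\mathcal O_D)-\lambda.\tag{iii}$$

Now $D$ contains an integral curve of degree at least three. So it imposes at least three conditions on linear forms and six on quadrics. Since $h^2(\mathcal L)=h^0(\mathcal I_D(1))$,
$$\lambda\le h^0(\mathcal I_D(2))+h^1(\mathcal V)+h^2(\mathcal L)\le8+1+2.$$
Hence $3\mid\lambda$. By (iii), $\chi(\mathcal O_D)$ is prime to three and $\deg D\le12$. Lemmas 8 and 9 exclude $\deg D\le9$.

If $\deg D=12$, then (iii) and $\chi(\mathcal O_D)\geq-10$ force $\lambda=0$ and $\chi(\mathcal O_D)=-8$. So $\chi(\mathcal I_D(3))=1$, while $H^2(\mathcal I_D(3))=0$. The cokernel of a non-zero section of $\mathcal I_D(3)$ is pure of dimension one, of degree six, with $\chi=-1$. This again contradicts Lemmas 8 and 9. ∎

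### 4.3. Degenerate forms

In this subsection stability means slope-stability. We use Bogomolov's inequality, and the fact that a semistable reflexive sheaf with $c=d=0$ is trivial. The latter follows from [S, Theorem 2], since $X_{\mathbb C}$ is simply connected.

**Lemma 15.** *Let $\mathcal F$ be torsion-free of rank two, with $c(\mathcal F)\in\{0,1\}$, $h(\mathcal F)\geq-1$ and $H^2(\mathcal F(-1))=0$. Suppose that all its subsheaves have $c\le c(\mathcal F)$, and that the largest finite subsheaf of $\mathcal F^{\vee\vee}/\mathcal F$ has length at most $11$. Then $\epsilon(\mathcal F)=0$.*

*Proof.* Let $\mathcal R=\mathcal F^{\vee\vee}$. It is semistable, or an extension of an ideal sheaf by $\mathcal O(1)$. In both cases $d(\mathcal R)\geq0$. Since
$$d(\mathcal R)+\deg(\mathcal R/\mathcal F)=d(\mathcal F)\le6,$$
Lemmas 8 and 9 give $\epsilon(\mathcal R/\mathcal F)=0$.

Let $\lambda$ be the length of $\mathcal Ext^1(\mathcal R,\mathcal O)$. As $\mathcal R^\vee=\mathcal R(-c)$, duality gives $2\epsilon(\mathcal R)=\lambda$ in $\mathbb Z/3$, and
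$$\lambda=\chi(\mathcal R(-1))+\chi(\mathcal R(-1-c)).$$
Here $\chi(\mathcal R(-1))\le h^0(\mathcal R(-1))\le1$. If $c=1$, then $\chi(\mathcal R(-2))=\chi(\mathcal R(-1))-2+d(\mathcal R)$. So $\lambda\le6$, and $3\mid\lambda$. ∎

**Proposition 16.** *The Pfaffian of $\xi$ is non-zero.*

*Proof.* Suppose that $\xi$ has generic rank $2j$, with $1\le j\le3$. Let $\mathcal N'$ be the saturation of its image. It is reflexive, and $\xi$ induces an injective skew-symmetric map $\mathcal N'^*\to\mathcal N'$, whose Pfaffian has degree $e=c(\mathcal N')+j\geq0$. Let $\mathcal P$ be its cokernel.

Let $\mu$ be the length of $\mathcal Ext^1(\mathcal N',\mathcal O)$. Enlarge $\mathcal N/\mathcal N'$, inside its bidual, by the largest finite subsheaf of the quotient. The resulting sheaf $\mathcal Q$ has depth at least two at closed points. By local duality, it contains $\mathcal N/\mathcal N'$ with colength $\mu$.

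Condition (S) leaves five possibilities.

| $(j,e)$ | $r(\mathcal Q)$ | $c(\mathcal Q)$ | non-zero subsheaves of $\mathcal Q$ | $h^0(\mathcal Q)+h^0(\mathcal Q(-1))$ |
|---|---|---|---|---|
| $(1,0)$ | $6$ | $-1$ | $c\le0$, and $c\le-1$ in rank $\geq3$ | $\le2$ |
| $(2,0)$ | $4$ | $0$ | $c\le0$ | $\le4$ |
| $(2,1)$ | $4$ | $-1$ | $c\le-1$ | $0$ |
| $(3,0)$ | $2$ | $1$ | $c\le1$ | $\le7$ |
| $(3,1)$ | $2$ | $0$ | $c\le0$ | $\le2$ |

If $e=0$ then $\mathcal P=0$. If $e=1$ then $\mathcal P$ is pure and supported on a hyperplane section.

*Step 1. The sheaf $\mathcal Q$ has $\epsilon\neq0$.*

Let $T$ be a general hyperplane section. We have $\mathcal N'^*\subset\mathcal N'\subset E$, and $E$ has no sections on $X$ or on $T$. Serre duality then shows that $\mathcal Q$ and $\mathcal Q(-1)$ have no $H^2$ or $H^3$, and that $\mathcal N'_T$ has only $H^1$. Therefore
$$0\le h^0(\mathcal Q_T)\le h^1(\mathcal N'_T)=1+h(\mathcal Q).\tag{iv}$$
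Comparing $\mathcal N'^*$ with $\mathbb D\mathcal N'$ gives $2\epsilon(\mathcal N')-\mu=\epsilon(\mathcal P)=0$, and
$$\mu=1+\chi(\mathcal Q)+\chi(\mathcal Q(-1))+\chi(\mathcal P).\tag{v}$$
For $e=0$ the table gives $\mu\le8$.

For $e=1$, Bogomolov's inequality gives $h(\mathcal Q)\le2$. So
$$h^0(\mathcal P_T)\le h^1(\mathcal N'^*_T)=h^1(\mathcal N'_T)\le3.$$
The numbers $h^0(\mathcal P_T(-n))=h^1(\mathcal P_T(n))$ decrease strictly with $n$ until they vanish. Hence $h^0(\mathcal P)\le6$ and $h^2(\mathcal P)\le3$, so that $\mu\le12$.

In all cases $3\mid\mu$. It follows that $\epsilon(\mathcal N')=0$, and $\epsilon(\mathcal Q)=\epsilon(\mathcal N)\ne0$. Lemma 15 and (iv) now exclude $j=3$.

*Step 2. The cases where $c(\mathcal Q)=-1$.*

By (iv), $d(\mathcal Q)\le3$, unless $j=1$ and $d(\mathcal Q)=6$. In that event $h(\mathcal Q)=0$, and (v) reads $\mu=1+2\chi(\mathcal Q(-1))$. This forces $\mu=1$, which is impossible.

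Let $\mathcal Q_0\subset\mathcal Q$ be the largest subsheaf with $c=0$, possibly zero. The bidual $\mathcal R$ of $\mathcal Q/\mathcal Q_0$ is stable, of rank at least four, with $c=-1$. By Bogomolov's inequality $d(\mathcal R)\geq3$. Hence $d(\mathcal Q)=d(\mathcal R)=3$ and $d(\mathcal Q_0)=0$, and $\mathcal Q/\mathcal Q_0$ has finite colength $\lambda$ in $\mathcal R$. The sheaf $\mathcal Q_0$ has depth at least two at closed points, so it is trivial.

We have $\chi(\mathcal R)\le0$ and $h(\mathcal R)>0$, so $H^1(\mathcal R(-1))\ne0$. A non-split extension of $\mathcal O(1)$ by $\mathcal R$ is reflexive and semistable, with $c=d=0$. So it is trivial. Therefore $\epsilon(\mathcal R)=0$ and $\chi(\mathcal R(-1))=-1$, and $\lambda$ must be prime to three.

If $j=2$, then $\mathcal Q_0=0$ and $\lambda=0$. If $j=1$, then (v) reads $\mu=2-2\lambda$, so $\lambda=1$. Both are contradictions.

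*Step 3. The case $(j,e)=(2,0)$.*

Since $\mathcal Q$ is not trivial, (iv) gives $d(\mathcal Q)=3$ and $h(\mathcal Q)=1$. Then (v) reads $\mu=2+2\chi(\mathcal Q(-1))$. So $\mu=0$ and $h^1(\mathcal Q(-1))=1$. Consider the non-split extension
$$0\to\mathcal Q\to\mathcal E\to\mathcal O(1)\to0.$$
The sheaf $\mathcal E(-1)$ is acyclic, $h^0(\mathcal E)\geq h(\mathcal E)=5$, and all subsheaves of $\mathcal E$ have $c\le1$.

A subsheaf of rank at most two has at most four sections. Indeed, filter it by the saturation of a section. Since $X(k)=\emptyset$, a proper subsheaf of $\mathcal O(1)$ has at most three sections. The only other possibilities are that the subsheaf contains $\mathcal O(1)$, or is an extension of $\mathcal O(1)$ by $\mathcal O$, necessarily split. Both contradict $H^0(\mathcal E(-1))=0$.

So there is an injection $\mathcal O^3\to\mathcal E$. Let $\mathcal L$ be the torsion of its cokernel, and let $\mathcal F$ be the torsion-free quotient, of rank two. Either $\mathcal L=0$, or $\mathcal L$ is torsion-free of rank one on a hyperplane section. Thus $\epsilon(\mathcal F)=\epsilon(\mathcal Q)\neq0$ and $H^2(\mathcal F(-1))=0$, and the subsheaves of $\mathcal F$ have $c\le c(\mathcal F)$. By (iv),
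$$h(\mathcal L)\le h^0(\mathcal E_T)-3\le2+4-3,$$
so $h(\mathcal F)=2-h(\mathcal L)\geq-1$.

If $\mathcal L\ne0$, then $\chi(\mathcal L_T)=d(\mathcal F)\geq0$. Since $\mathcal L_T$ has rank one on an integral plane cubic, $h^1(\mathcal L_T)\le1$ and $h^1(\mathcal L_T(n))=0$ for $n>0$. In either case $h^1(\mathcal F(-1))=h^2(\mathcal L(-1))\le1$. So the finite part of $\mathcal F^{\vee\vee}/\mathcal F$ has length at most two. Lemma 15 gives $\epsilon(\mathcal F)=0$, a contradiction. ∎

### 4.4. End of the proofs

*Proof of Theorem 3.* The cubic and its coprime point are defined over a finitely generated subfield. Let $k\subset\mathbb C$ be the quadratic closure of this subfield. It suffices to show that (H) fails over $k$.

Suppose that it holds. By specialization it also holds over $k((u))$, a field that embeds into $\mathbb C$. Propositions 12 and 13 provide the bundle $E$ over that field. Propositions 14 and 16 then contradict each other. ∎

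*Proof of Theorem 2.* The perfect closure of $k$ is a union of towers of quadratic extensions, so we may assume that $k$ is perfect. Suppose that $X(k)=\emptyset$. By Lemma 5, $X$ lifts to a smooth cubic with a coprime point over the fraction field of $W(k)$.

By Theorem 3, this lift has a coprime point of degree at most $11$ over a tower of quadratic extensions. The residue field $k'$ of the tower is obtained from $k$ by extensions of degree at most two. By specialization, $X_{k'}$ has a coprime point of degree at most $11$. Theorem 4 gives $X(k')\neq\emptyset$, and therefore $X(k)\ne\emptyset$. ∎

### 4.5. Two complements

A smooth cubic threefold with a rational point is unirational over its ground field, in every characteristic [K]. Theorem 2 thus has the following consequence.

**Corollary 17.** *A smooth cubic threefold over a field of characteristic two is unirational if and only if it has a zero-cycle of degree one.*

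*Remark.* For a point of degree ten, Section 2.3 finds a line on the intersection of the five quadrics $\operatorname{Tr}(a^2z_i)=0$ in $\mathbb P(L)=\mathbb P^9$. In characteristic two these quadrics are double hyperplanes, and the problem becomes a linear section of $G(2,5)$. We know of no substitute for this step in other characteristics.
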